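\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\id}{{\rm id}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\supp}{\operatorname{supp}}

\title{Injectivity almost everywhere for limits of Sobolev homeomorphisms: the sharp exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that a nonconstant limit of $W^1_p$-homeomorphisms whose inner distortions are bounded in $L_1$ is injective almost everywhere if $p\geq\lfloor n/2\rfloor$. Neither $\lfloor n/2\rfloor$ nor the integrability exponent $1$ can be lowered. Without a bound on the distortion, we show that weak limits with positive Jacobian are always injective almost everywhere exactly when $p>\lfloor n/2\rfloor$, or $p=\lfloor n/2\rfloor$ and $n\leq4$. This answers a question of Bouchala, Hencl and Zhu. The proof also shows that the Jacobian of a $W^1_2$-homeomorphism in $\R^4$ does not change sign.

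{\it Keywords:} finite distortion, injectivity almost everywhere, linking number, nonlinear elasticity.

{\it Mathematics Subject Classification} (2020): Primary: 30C65; Secondary: 46E35, 74B20.
\end{abstract}

\section*{Introduction}

An equilibrium of a hyperelastic body $\Omega\subset\R^n$ is sought as a minimizer of the total energy
\[
I(\varphi)=\int_\Omega W(x,D\varphi)\,dx .
\]
The direct method \cite{Ball} produces it as a weak limit of admissible deformations. Even if these are homeomorphisms, one has to check that matter does not interpenetrate in the limit. The usual requirement is that the limit be \emph{injective almost everywhere} (a.e.), that is, injective outside a null set.

Molchanova and Vodop$'$yanov \cite[Theorem 2.1]{MV} obtained this property for weak $W^1_{n-1,\loc}$-limits of homeomorphisms between two fixed Lipschitz domains, with nonnegative Jacobians, and based an existence theorem on it. Their hypothesis on pullback operators amounts, in its weakest form, to an $L_1$-bound for the inner distortion
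\[
K_I(x,\varphi)=\frac{|\operatorname{Adj}D\varphi(x)|^n}{|J(x,\varphi)|^{n-1}} .
\]
Constant limits must be set aside in that statement, as M\"obius automorphisms of a ball show. The exponent $n-1$ ensures that the inverse mappings are bounded in $W^1_n$, and hence locally equicontinuous.

Weak limits in $W^1_p$ with $p\leq n-1$ were studied further in \cite{BHM,DHM,CDH}. Throughout the paper we write
\[
m=\lfloor n/2\rfloor .
\]
The strongest result known to us is due to Bouchala, Hencl and Zhu \cite[Theorem 1.1]{BHZ}: \emph{if $p>m$, or if $n\leq3$ and $p\geq1$, then a weak $W^1_p$-limit $\varphi_0$ of homeomorphisms is injective a.e., provided that $J(x,\varphi_0)>0$ a.e.} They ask whether $p>m$ is sharp. We settle the remaining range $p\leq m$, both with and without the bound on $K_I$. Our main result is the following.

\begin{theorem*}[Theorem \ref{thm:main} below]
Let $n\geq3$, and let $\varphi_k\in W^1_{m,\loc}(\Omega)$ be homeomorphisms with finite distortion whose inner distortions are bounded in $L_1(\Omega)$. If $\varphi_k\to\varphi_0$ a.e., then $\varphi_0$ is constant or injective a.e.
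\end{theorem*}

No bound on the Sobolev norms is required, and nothing is assumed about the boundary, the images or the Jacobian of the limit. Both exponents are optimal. For $L_s$ with $s<1$ this is an elementary observation (Section \ref{sec:examples}). For the Sobolev exponent it is part (a) of the next theorem.

\begin{theorem*}[Theorem \ref{thm:example} below]
For $n\geq4$ there is a mapping of a cube which has positive Jacobian a.e., is not injective a.e., and is a weak limit of homeomorphisms of the cube onto itself
\begin{enumerate}
\item[\rm(a)] in every $W^1_p$, $p<m$, with inner distortions bounded in $L_1$;
\item[\rm(b)] in $W^1_m$, if $n\geq5$.
\end{enumerate}
\end{theorem*}

Dimension four is a true exception in (b). In Theorem \ref{thm:four} we prove injectivity a.e.\ for $n=4$, $p=2$ with no bound on the distortion. Together with \cite{BHZ}, these results give the complete answer.

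\begin{corollary*}
Let $n\geq2$ and $1\leq p<\infty$. The assertion ``if $\varphi_0$ is a weak $W^1_p$-limit of homeomorphisms in $\R^n$ and $J(x,\varphi_0)>0$ a.e., then $\varphi_0$ is injective a.e.'' holds if and only if $p>m$, or $p=m$ and $n\leq4$.
\end{corollary*}

The same threshold appears in Haj\l asz's question whether the Jacobian of a Sobolev homeomorphism can change sign. It cannot for $p>m$ or $n\leq3$ \cite{HM}, and the same is true of weak limits \cite{HO}. It can for $p<m$ \cite{HV,CHT}. For $p=m$, $n\geq4$, there are results under extra hypotheses \cite{GH}, and the general case is listed as open in \cite{Hencl,Petr}. Theorem \ref{thm:four} settles it for $n=4$. We do not decide it for $n\geq5$.

The use of linking numbers in these problems is due to Hencl and Mal\'y \cite{HM}, and blowing up at two points with a common image is the method of \cite{BHZ}. Those proofs rely on uniform convergence on $m$-dimensional spheres, which fails for $p=m\geq2$. We replace it by the convergence of minors at all scales of the target in Theorem \ref{thm:main}, and by an invariant of two spheres and a torus in Theorem \ref{thm:four}.

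Section 1 collects the auxiliary facts. The two injectivity theorems are proved in Section 2, and Section 3 gives an application to elasticity. Section 4 contains the counterexamples. The topological invariant is discussed in the Appendix.

\section{Mappings with finite distortion}

Below, $\Omega\subset\R^n$ is a bounded domain, $B$ is the unit ball, and a homeomorphism $\varphi\colon\Omega\to\R^n$ is a homeomorphism onto its image. Its degree $\deg\varphi=\pm1$ tells whether it is sense-preserving. Matrices carry the operator norm. A mapping $\varphi\in W^1_{1,\loc}$ has \emph{finite distortion} if $D\varphi=0$ a.e.\ on the zero set of the Jacobian. We put $K_I=0$ on that set; the customary value $1$ would make no difference to our hypotheses.

Let $\ell(x,\varphi)$ be the least singular value of $D\varphi(x)$, and let $\Lambda^jD\varphi$ be the matrix of minors of order $j$. For a mapping with finite distortion, a.e.,
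\begin{equation}\label{eq:minors}
|J|=K_I\ell^n,\qquad |\Lambda^jD\varphi|\leq K_I\ell^j=K_I^{1-j/n}|J|^{j/n},\quad 1\leq j\leq n .
\end{equation}

If $\varphi$ is approximately differentiable at every point of a measurable set $E$, then for measurable $u\geq0$ we have the area formula \cite[3.1.8, 3.2.5]{Fed}
\begin{equation}\label{eq:area}
\int_E u\,|J(x,\varphi)|\,dx=\int_{\R^n}\sum_{x\in E\cap\varphi^{-1}(y)}u(x)\,dy .
\end{equation}
For a homeomorphism with finite distortion and $1\leq j<n$, H\"older's inequality therefore gives
\begin{equation}\label{eq:push}
\int_\Omega|u\circ\varphi|\,|\Lambda^jD\varphi|\,dx\leq\|u\mid L_{n/j}\|\,\|K_I\mid L_1(\Omega)\|^{1-j/n}.
\end{equation}
Thus the image of the measure $|\Lambda^jD\varphi|\,dx$ under $\varphi$ has a density in $L_{n/(n-j)}(\R^n)$, with norm at most $\|K_I\mid L_1\|^{1-j/n}$.

If $g\in W^1_j(B)$, and $\omega$, $\beta$ are smooth forms of degrees $n-j$, $j-1$ with compact supports in $B$, $\R^n$ respectively, then smooth approximation yields
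\begin{equation}\label{eq:stokes}
\int_B\omega\wedge g^*d\beta=\pm\int_B d\omega\wedge g^*\beta .
\end{equation}

We need the Gauss linking integral. Let $n\geq3$, $b=m$ and $a=n-1-m$, so that $1\leq a\leq b$. Let $\omega$, $\eta$ be smooth closed forms of degrees $n-a$, $n-b$ with compact supports in $B$. Let $\sigma$ be the normalized solid angle form on $\R^n\setminus\{0\}$. For continuous $g,h\in W^1_m(B)$ with $g(\supp\omega)\cap h(\supp\eta)=\emptyset$, put
\[
\lk(g,h)=\int_{B\times B}\omega(x)\wedge\eta(x')\wedge\bigl(g(x)-h(x')\bigr)^*\sigma .
\]
Only minors of order $a$ of $Dg$ and of order $b$ of $Dh$ occur here, so the integral is continuous under mollification. By Stokes' theorem it depends only on the homotopy class of $g(x)-h(x')$, as a mapping from a neighborhood of $\supp\omega\times\supp\eta$ into $\R^n\setminus\{0\}$. We use three consequences.
\begin{enumerate}
\item[(L1)] If $g(B)\cap h(B)=\emptyset$, then $\lk(g,h)=0$, since $B\times B$ is contractible.
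\item[(L2)] If $g$ is a homeomorphism and the supports are disjoint, then $\lk(g,g)=\deg g\cdot\lk(\id,\id)$. Indeed, the complement of the diagonal in $B\times B$ is homotopy equivalent to $S^{n-1}$, and on it $g(x)-g(x')$ has degree $\deg g$.
\item[(L3)] Given invertible matrices $A,A'$, let $\omega=A^*\omega_0$ and $\eta=A'^*\eta_0$, where $\omega_0,\eta_0$ have disjoint supports and are Poincar\'e dual to two small once-linked spheres of dimensions $a,b$ near the origin. Then $\lk(A,A')=\pm1$.
\end{enumerate}

\section{Almost-everywhere injectivity}

\begin{theorem}\label{thm:main}
Let $n\geq3$, and let $\varphi_k\colon\Omega\to\R^n$ be homeomorphisms with finite distortion such that
\begin{enumerate}
\item $\varphi_k\in W^1_{m,\loc}(\Omega)$;
\item $\|K_I(\cdot,\varphi_k)\mid L_1(\Omega)\|\leq M$;
\item $\varphi_k$ converges a.e.\ to a mapping $\varphi_0\colon\Omega\to\R^n$.
\end{enumerate}
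Then either $\varphi_0$ is a.e.\ equal to a constant, or $\varphi_0$ is injective a.e., has the Luzin $\N^{-1}$-property and is approximately differentiable a.e. In the second case, if the $\varphi_k$ are sense-preserving, then $J(x,\varphi_0)>0$ a.e.
\end{theorem}

\begin{theorem}\label{thm:four}
Let $n=4$, and let homeomorphisms $\varphi_k$ converge weakly in $W^1_2(\Omega)$ to $\varphi_0$. Then $\varphi_0$ is injective a.e.\ on the set where $J(x,\varphi_0)\neq0$. If the $\varphi_k$ are sense-preserving, then $J(x,\varphi_0)\geq0$ a.e. In particular, the Jacobian of a $W^1_{2,\loc}$-homeomorphism of a domain in $\R^4$ does not change sign.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}

We pass to subsequences without changing notation. The first lemma adapts the arguments of \cite{KM,MV} for the $\N^{-1}$-property, which says that preimages of null sets are null.

\begin{lemma}\label{lem:N}
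If $\varphi_0$ is not a.e.\ constant, then it has the $\N^{-1}$-property, it is approximately differentiable a.e., and $J(x,\varphi_0)\neq0$ a.e.
\end{lemma}

\begin{proof}
By \eqref{eq:push}, the densities of the images of $|D\varphi_k|\,dx$ under $\varphi_k$ may be assumed to converge weakly in $L_{n/(n-1)}$ to some $w$. Hence, for $u\in C_0^\infty(\R^n)$, the function $u\circ\varphi_0$ has total variation at most $\int|\nabla u|\,w\,dy$. Taking for $u$ truncated coordinate functions, we see that $\varphi_0$ is approximately differentiable a.e.

Fix a ball $B'\Subset\Omega$ and put $\mu(E)=|B'\cap\varphi_0^{-1}(E)|$. Let $u=1$ on $B(y,r)$, $u=0$ outside $B(y,2r)$, and $|\nabla u|\leq2/r$. The Sobolev--Poincar\'e and H\"older inequalities give
\[
\min\bigl\{\mu(B(y,r)),\,\mu(\R^n\setminus B(y,2r))\bigr\}\leq C\int_{B(y,2r)}w^{n/(n-1)} .
\]
Letting $r\to0$, we find that $\mu$ is either a point mass or has no atoms. Intersecting balls $B'$ are of the same type, so the first case makes $\varphi_0$ constant on $\Omega$. In the second case the first entry is the smaller one for all small $r$, uniformly in $y$. Then $\mu\leq Cw^{n/(n-1)}dy$, which proves the $\N^{-1}$-property. Finally, \eqref{eq:area} now shows that $J(x,\varphi_0)\neq0$ a.e.
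\end{proof}

Assume from now on that $\varphi_0$ is not constant. We next choose the scales of the blow-up. Let $\kappa_k=K_I(x,\varphi_k)\,dx$ and $\rho_k=2^{-k-k^3}$. We may assume that $\kappa_k$ converges weakly to a measure $\kappa$ on $\overline\Omega$, and that
\begin{equation}\label{eq:fast}
\int_\Omega\min\{1,|\varphi_k-\varphi_0|\}\,dx\leq\rho_k^{n+2},\qquad
\Bigl|\int u\,d(\kappa_k-\kappa)\Bigr|\leq\rho_k^{n+2}
\end{equation}
for all $1$-Lipschitz $u$ with $|u|\leq1$.

For fixed $k$, a \emph{cell of generation $i$} is a set
\[
P=\{x\in Q\cap\Omega:\ 2^e\leq\ell(x,\varphi_k)<2^{e+1},\ 2^{-e}\varphi_k(x)\in Q'\},
\]
where $e\in\Z$ and $Q,Q'$ are half-open dyadic cubes of side $2^{-i}$. Any two cells are nested or disjoint. For an integer $q\geq1$, call $P$ \emph{$q$-heavy} if $\kappa_k(P)\geq2^{-in}/q$. Let $U_k(q,i)$ be the union of the $q$-heavy cells of generation $i$, and put
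\[
E_k(q,L,i)=U_k(q,i)\setminus\bigcup_{l=L}^{L^3}U_k(q,i+l),\qquad L\geq2 .
\]
A point cannot belong to both $E_k(q,L,i)$ and $E_k(q,L,i')$ if $L\leq i'-i\leq L^3$. So it belongs to $E_k(q,L,i)$ for at most $L$ out of any $L^3$ consecutive indices $i$. If $L\leq k$, these make up a fraction at most $2L^{-2}$ of the indices $k<i\leq k+k^3$. Averaging, we find $i_k$ in this range such that
\[
\int\Psi_k\,d\kappa_k\leq2M,\qquad\text{where}\quad\Psi_k=\sum_{q\geq1}\sum_{L=2}^k2^{-q}\chi_{E_k(q,L,i_k)} .
\]
Put $r_k=2^{-i_k}\geq\rho_k$ and $\Phi_k(x)=r_k^{-n}\int_{B(x,r_k)}\Psi_k\,d\kappa_k$. By Fubini's theorem,
\begin{equation}\label{eq:Phi}
\int_\Omega\Phi_k\,dx\leq CM .
\end{equation}

Call $x_0$ \emph{regular} if $\varphi_0$ has an invertible approximate derivative $A$ at $x_0$, and $|\kappa-c\,dx|(B(x_0,r))=o(r^n)$ for some constant $c$. Almost every point is regular. At such a point put
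\[
g_k(x)=r_k^{-1}\bigl(\varphi_k(x_0+r_kx)-\varphi_0(x_0)\bigr),\qquad K_k=K_I(\cdot,g_k).
\]
By \eqref{eq:fast}, locally in $\R^n$,
\begin{equation}\label{eq:blow}
g_k\to A\ \text{ in measure},\qquad K_k\,dx\to c\,dx\ \text{ weakly}.
\end{equation}

The next lemma is the main step. It says that the minors of $g_k$ do not concentrate at any place or scale in the target. That a defect in the convergence of minors is a ``vertical cycle'' is an idea from the theory of Cartesian currents \cite{GMS}.

\begin{lemma}\label{lem:key}
Let $x_0$ be regular, and restrict $k$ to a subsequence along which $\Phi_k(x_0)$ is bounded. Let $1\leq j\leq m$, and let $\omega$, $\alpha$ be smooth forms of degrees $n-j$, $j$ with compact supports in $B$, $\R^n$ respectively. Then
\[
\sup_S\Bigl|\int_B\omega\wedge\bigl((S\circ g_k)^*\alpha-(S\circ A)^*\alpha\bigr)\Bigr|\to0,
\]
where $S$ runs over all mappings $S(y)=(y-y_0)/t$ with $y_0\in\R^n$, $t>0$.
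\end{lemma}

\begin{proof}
Take any sequence $S_k(y)=(y-y_k)/t_k$, and put $G_k=S_k\circ g_k$, $A_k=S_k\circ A$. For $0\leq j\leq m$ define matrix-valued measures on $B\times\R^n$ by
\[
\langle\Gamma^j_k,u\rangle=\int_B\bigl(u(x,G_k)\,\Lambda^jDG_k-u(x,A_k)\,\Lambda^jDA_k\bigr)\,dx,
\]
with $\Lambda^0=1$. They are locally bounded, by \eqref{eq:push} and the invariance of $K_I$ under similarities. It suffices to prove that their weak limits $\Gamma^j$ along any subsequence vanish.

\emph{Step 1: $\Gamma^0=0$.} If $t_k\to0$, both terms tend to zero, because $g_k\to A$ in measure and $A$ is invertible. If $\inf t_k>0$, then $G_k-A_k\to0$ in measure.

\emph{Step 2.} Call a measure on $B\times\R^n$ \emph{thin} if it vanishes on $Z\times\R^n$ whenever $|Z|=0$, and is concentrated on a countable union of sets of finite Hausdorff measure $\mathcal H^n$. Sums and limits in total variation of thin measures are thin. We claim that $\Gamma^j$ is thin for $j\geq1$.

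The term with $A_k$ has mass at most $Ct_k^{-j}\min\{1,R^nt_k^n\}$ on $B\times B(0,R)$. Its limit is therefore zero unless a subsequence of $S_k$ converges to a similarity. In that case the limit is a multiple of the area measure on an affine graph, and so is thin.

For the term with $G_k$, fix $R,\Theta>1$, write $\lambda_k=\ell(\cdot,G_k)$, and put
\[
X_k=\{x\in B:\ |G_k(x)|<R,\ \Theta^{-1}\leq\lambda_k(x)\leq\Theta\}.
\]
By \eqref{eq:minors}, on the rest of $B\cap\{|G_k|<R\}$ we have
\[
|\Lambda^jDG_k|\leq K_k\lambda_k^j\leq\Theta^{-1}\bigl(K_k+|J(\cdot,G_k)|\bigr).
\]
By \eqref{eq:area} and \eqref{eq:blow}, this part has mass at most $C_R/\Theta$. On $X_k$ we have $|\Lambda^jDG_k|\leq\Theta^jK_k$.

Pull back the cells and the sets $U_k$, $E_k$ by $x\mapsto x_0+r_kx$. A cell $P$ of generation $i_k+l$ then lies in a cube of side $2^{-l}$, and $G_k(P)$ lies in a cube of side $2^{e-l}/t_k$. The cell is $q$-heavy when $\int_PK_k\geq2^{-ln}/q$. If it meets $X_k$, then $(2\Theta)^{-1}\leq2^e/t_k\leq\Theta$. Consequently $X_k$ meets at most $C_{R,\Theta}$ cells of generation $i_k$, and
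\[
\int_{X_k\setminus U_k(q,i_k)}K_k\,dx\leq C_{R,\Theta}/q .
\]
Let $\mu_k$ be the image of $K_k\chi_{X_k\cap U_k(q,i_k)}\,dx$ under $x\mapsto(x,G_k(x))$, and let $\mu$ be a weak limit of the $\mu_k$. As we may let $q\to\infty$ and then $\Theta\to\infty$, it is enough to show that $\mu$ is thin on $B\times\R^n$.

By \eqref{eq:blow}, the projection of $\mu$ to $B$ is at most $c\,dx$. Since $\Phi_k(x_0)$ is bounded, we may assume that the limits
\[
\varepsilon_L=\lim_k\int_{B\cap E_k(q,L,i_k)}K_k\,dx
\]
exist, and then $\sum_L\varepsilon_L<\infty$. Among the $q$-heavy cells of generations $i_k+l$, $L\leq l\leq L^3$, that meet $X_k$, select the maximal ones. They cover $X_k\cap U_k(q,i_k)\setminus E_k(q,L,i_k)$. They are disjoint and lie in a fixed ball, so their generations satisfy $\sum2^{-ln}\leq Cq$. In particular, their number is bounded independently of $k$.

The graph of $G_k$ over such a cell lies in a closed ball of radius $C\Theta2^{-l}$. Passing to the limit in the centers and radii, we obtain a finite union $Z_L$ of closed balls such that $\mu$ has mass at most $\varepsilon_L$ outside $Z_L$. Their radii are at most $C\Theta2^{-L}$, and the sum of the $n$th powers of the radii is at most $C\Theta^nq$. By the Borel--Cantelli lemma, $\mu$ is concentrated on the union of the sets $\bigcap_{L\geq L_0}Z_L$. Each of these has finite $\mathcal H^n$-measure, and the claim follows.

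\emph{Step 3: induction on $j$.} Suppose that $\Gamma^{j-1}=0$. Since $\Gamma^j$ is thin, it disintegrates as $\int_B\Gamma_x\,dx$. A set of finite $\mathcal H^n$-measure meets almost every fiber $\{x\}\times\R^n$ in a finite set \cite[2.10.25]{Fed}. Hence $\Gamma_x$ is purely atomic for a.e.\ $x$.

Apply \eqref{eq:stokes} to $G_k\in W^1_m(B)$ and to $A_k$. In the limit, $\Gamma^j$ annihilates every form $\omega(x)\wedge d\beta(z)$. Use a countable dense family of forms $\beta$. Then, for a.e.\ $x$, each column of $\Gamma_x$, regarded as a $j$-vector-valued measure on $\R^n$, annihilates all $d\beta$. Test with
\[
\beta=\zeta\bigl((z-z_0)/\varepsilon\bigr)\,(z-z_0)_{i_1}\,dz_{i_2}\wedge\dots\wedge dz_{i_j},
\]
where $\zeta\in C_0^\infty(B)$ equals $1$ near the origin. As $\varepsilon\to0$, the forms $d\beta$ stay bounded and tend to zero off $z_0$, while at $z_0$ they equal $dz_{i_1}\wedge\dots\wedge dz_{i_j}$. So $\Gamma_x$ has no atom at any $z_0$, and therefore $\Gamma^j=0$.
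\end{proof}

\begin{lemma}\label{lem:link}
Let $x_1,x_2$ be regular points, not necessarily distinct, with $\varphi_0(x_1)=\varphi_0(x_2)$ and $\varliminf_k(\Phi_k(x_1)+\Phi_k(x_2))<\infty$. Then $x_1=x_2$. If the $\varphi_k$ are sense-preserving, then $J(x_1,\varphi_0)>0$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which the sum is bounded. Let $g_k\to A$ and $h_k\to A'$ be the blow-ups at $x_1$ and $x_2$, and choose $\omega,\eta$ by (L3). For large $k$ the integral $\lk(g_k,h_k)$ is defined. We claim that
\begin{equation}\label{eq:lk}
\lk(g_k,h_k)\to\lk(A,A')=\pm1 .
\end{equation}

For multi-indices $I,I'$ of lengths $a,b$, let $u_k$ be the density of the image of $\omega\wedge dg_k^I$ under $g_k$. Let $v_k$ be the density of the image of $\eta\wedge dh_k^{I'}$ under $h_k$. Define $u,v$ in the same way for $A,A'$. Then $\lk(g_k,h_k)$ is a fixed linear combination of integrals
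\[
\int_{\R^n}(N*u_k)\,v_k\,dy,\qquad N(y)=y_i/|y|^n .
\]
By \eqref{eq:push} and Lemma \ref{lem:key}, $v_k\to v$ weakly in $L_{n/(n-b)}$. It remains to show that $N*f_k\to0$ strongly in the dual space $L_{n/b}$, where $f_k=u_k-u$.

The functions $f_k$ are bounded in $L_{n/(b+1)}$, and $n/(b+1)>1$. Write $N=\sum_t t^{1-n}\zeta(\cdot/t)$, where $t$ runs over the integer powers of $2$ and $\zeta\in C_0^\infty(\R^n\setminus\{0\})$. Lemma \ref{lem:key} with $\alpha=\zeta(-z)\,dz^I$ gives $|\zeta(\cdot/t)*f_k|\leq\varepsilon_kt^a$ everywhere and for all $t$, with $\varepsilon_k\to0$. Also $|\zeta(\cdot/t)*f_k|\leq Ct^n\mathcal Mf_k$, where $\mathcal M$ is the maximal operator. As in Hedberg's argument \cite{Hed},
\[
|N*f_k|\leq C\sum_t\min\{\varepsilon_kt^{-b},\,t\,\mathcal Mf_k\}\leq C\varepsilon_k^{1/(b+1)}(\mathcal Mf_k)^{b/(b+1)} .
\]
By the maximal theorem the right-hand side tends to zero in $L_{n/b}$. This proves \eqref{eq:lk}.

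If $x_1\neq x_2$, then $g_k(B)\cap h_k(B)=\emptyset$ for large $k$, and \eqref{eq:lk} contradicts (L1). So $x_1=x_2$. Now (L2) and \eqref{eq:lk} show that $\deg\varphi_k=\operatorname{sgn}\det A$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega_q$ be the set of regular points where $|J(x,\varphi_0)|\leq q$. By \eqref{eq:area}, \eqref{eq:Phi} and Fatou's lemma,
\[
\varliminf_k\sum_{x\in\Omega_q\cap\varphi_0^{-1}(y)}\Phi_k(x)<\infty
\]
for all integers $q$ and all $y$ outside a null set $Z$. Lemma \ref{lem:link} thus applies to any two regular points outside $\varphi_0^{-1}(Z)$ with the same image. By Lemma \ref{lem:N}, $|\varphi_0^{-1}(Z)|=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:four}}

Let $n=4$. Fix two round $2$-spheres $S_1,S_2\subset B(0,\frac12)$ which meet transversally at exactly two points $P,Q$. Join $P$ to $Q$ by smooth arcs $\gamma_i\subset S_i$, and let $\gamma$ be the loop that they form. Near $P$ choose coordinates $(\xi,\xi')\in\R^2\times\R^2$ in which $S_1=\{\xi'=0\}$, $S_2=\{\xi=0\}$, and $\gamma_2$ is a ray. For a small $\rho$, let
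\[
T=\{|\xi|=|\xi'|=\rho\}\subset B(0,\tfrac12).
\]
This torus bounds the solid torus $\{|\xi|\leq\rho,\ |\xi'|=\rho\}$, which $\gamma$ crosses once. So $T$ and $\gamma$ have linking number $\pm1$. Let $c_1,c_2$ be circles generating $H_1(T)$, and let $4\delta=\operatorname{dist}(T,S_1\cup S_2)$. Put
\[
e(u)=|u|^2+|u|\,|Du|+\chi_{\{|u|\geq\delta\}}\Bigl(1+\frac{|Du|^2}{|u|^2}\Bigr).
\]

\begin{lemma}\label{lem:four}
There is $\varepsilon>0$ with the following property. If $g,h\in W^1_2(B)$ are continuous mappings into $\R^4$ and
\[
\int_B\bigl(e(g-\id)+e(h-\id)\bigr)\,dx<\varepsilon,
\]
then $g(B)\cap h(B)\neq\emptyset$. If, moreover, $g=h$ is a homeomorphism, then it is sense-preserving.
\end{lemma}

\begin{proof}
By Fubini's theorem we can translate the whole configuration so that $g$ is of class $W^1_2$ on $S_1$ and on $\gamma_1$, and the integrals of $e(g-\id)$ over these sets are at most $C\varepsilon$. We arrange the same for $h$, $S_2$, $\gamma_2$. For small $\varepsilon$, the first two terms of $e$ give $|g-\id|<\delta$ on $\gamma_1$ and $|h-\id|<\delta$ on $\gamma_2$.

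Approximate $g|_{S_1}$ and $h|_{S_2}$, uniformly and in $W^1_2$, by smooth mappings $\tilde g$, $\tilde h$. For $u=\tilde g-\id$ and $\Sigma=\{x\in S_1:|u|>2\delta\}$ we then have
\begin{equation}\label{eq:Sigma}
\int_\Sigma\Bigl(1+\frac{|Du|^2}{|u|^2}\Bigr)\,d\mathcal H^2\leq C\varepsilon .
\end{equation}
Call $w\in B(0,\delta)$ \emph{bad} if $T+w$ meets $\tilde g(S_1)$, or if $c_1+w$ or $c_2+w$ meets the track of the homotopy $x+\theta u(x)$, $0\leq\theta\leq1$. If $x+\theta u(x)\in T+w$, then $2\delta<\theta|u(x)|<2$. Hence every bad $w$ is a value of one of the mappings
\begin{align*}
(x,y)&\mapsto x+u(x)-y &&\text{on }\{x\in\Sigma:|u|<2\}\times T,\\
(x,s,y)&\mapsto x+s\,u(x)/|u(x)|-y &&\text{on }\Sigma\times[0,2]\times c_i .
\end{align*}
These are smooth mappings of four-dimensional manifolds, with Jacobians at most $C(1+|Du|^2/|u|^2)$. By \eqref{eq:Sigma}, the bad set has measure at most $C\varepsilon$. The same holds for $\tilde h$. If $\varepsilon$ is small, some $w$ is bad for neither.

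Put $X=\R^4\setminus(T+w)$. By Alexander duality, a class in $H_2(X)$ is determined by its linking numbers with $c_1+w$ and $c_2+w$. So $\tilde g$, $\tilde h$ are homologous in $X$ to the inclusions $\iota_1$, $\iota_2$ of $S_1$, $S_2$. By Lemma \ref{lem:app} and formula \eqref{eq:index} of the Appendix,
\begin{equation}\label{eq:I}
\mathcal I(\tilde g,\tilde h)=\mathcal I(\iota_1,\iota_2)=\pm1 .
\end{equation}
If $g(B)\cap h(B)=\emptyset$, sufficiently close approximations have disjoint images. Then $\mathcal I(\tilde g,\tilde h)=0$, a contradiction.

Let now $g=h$ be a homeomorphism. The only zeros of $g(x)-g(x')$ on $S_1\times S_2$ are $(P,P)$ and $(Q,Q)$. As in (L2), their indices are $\deg g$ times those of $x-x'$. For close approximations, all zeros of $\tilde g(x)-\tilde h(x')$ lie near these two points, with the same total indices, and their images lie in the balls $B(P,2\delta),B(Q,2\delta)\subset X$. The loop formed from $\tilde g(\gamma_1)$ and $\tilde h(\gamma_2)$ stays within $2\delta$ of $\gamma$, so it is homotopic to $\gamma$ in $X$. Now \eqref{eq:index} gives $\mathcal I(\tilde g,\tilde h)=\deg g\cdot\mathcal I(\iota_1,\iota_2)$. By \eqref{eq:I}, $\deg g=1$.
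\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Almost all of $\Omega$ is an increasing union of sets on each of which $\varphi_0$ agrees with a Lipschitz mapping \cite[3.1.8]{Fed}. It therefore suffices to fix a Lipschitz mapping $\psi$ and to argue on $E=\{\varphi_0=\psi,\ J(\cdot,\varphi_0)\neq0\}$.

We may assume that the images of $|D\varphi_k|^2dx$ under $x\mapsto(x,|\varphi_k(x)-\psi(x)|)$ converge weakly to a finite measure $\pi$ on $\overline\Omega\times[0,\infty]$. The measures $\pi(\cdot\times(0,1/i])$ decrease to zero as $i\to\infty$, so their Lebesgue densities tend to zero a.e. Hence at almost every $x_0\in E$
\begin{equation}\label{eq:pi}
\pi\bigl(\overline B(x_0,r)\times[0,\infty]\bigr)=O(r^4),\qquad
\pi\bigl(\overline B(x_0,r)\times(0,\sqrt r\,]\bigr)=o(r^4).
\end{equation}
Also, at almost every $x_0\in E$, the mapping $\psi$ is differentiable and $\varphi_0$ is differentiable in the $L_2$ sense, with the same invertible derivative $A$.

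At a point with all these properties put
\[
g_{k,r}(x)=r^{-1}\bigl(\varphi_k(x_0+rA^{-1}x)-\varphi_0(x_0)\bigr),\qquad u=g_{k,r}-\id .
\]
Let first $k\to\infty$ and then $r\to0$. Then $u\to0$ in $L_2(B)$, and $Du$ stays bounded in $L_2(B)$ by \eqref{eq:pi}. Fix $R>\delta$. For small $r$, the inequalities $\delta\leq|u|\leq R$ force $\delta r/2\leq|\varphi_k-\psi|\leq2Rr$ at the corresponding point of $\Omega$. By \eqref{eq:pi}, the integral of $|Du|^2$ over this part of $B$ tends to zero. The integral of $|Du|^2/|u|^2$ over $\{|u|>R\}$ is at most $C/R^2$. As $R$ is arbitrary,
\[
\lim_{r\to0}\varlimsup_{k\to\infty}\int_Be(g_{k,r}-\id)\,dx=0 .
\]

If two distinct such points had the same image, their blow-ups would have disjoint images for small $r$, contrary to Lemma \ref{lem:four}. The same lemma shows that $g_{k,r}$ is sense-preserving for small $r$ and large $k$, that is, $\deg\varphi_k=\operatorname{sgn}\det A$. The last assertion of the theorem follows by taking a constant sequence on subdomains.
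\end{proof}

\section{Elasticity}

The existence theorem of \cite{MV} assumes coercivity with exponent $n$ and integrability of both distortion coefficients. Theorem \ref{thm:main} allows coercivity with exponent $\max\{2,m\}$ and needs only the inner distortion. In return, the class has to contain limits of homeomorphisms, which may open cavities.

Let $n\geq3$, let $\Omega$ have Lipschitz boundary, and let $p$ be an integer with $\max\{2,m\}\leq p\leq n$. Assume the following.

{\bf (a) polyconvexity:} $W(x,F)=G(x,F,\Lambda^2F,\dots,\Lambda^pF)$, where $G\geq0$ is a finite Carath\'eodory function and $G(x,\cdot)$ is convex.

{\bf (b) coercivity:} $W(x,F)\geq\alpha|F|^p+g(x)$, where $\alpha>0$ and $g\in L_1(\Omega)$.

Given $M>0$ and a nonconstant boundary datum $\overline\varphi$, let $\mathcal A(M;\overline\varphi)$ consist of those $\varphi\in W^1_p(\Omega)$ with trace $\overline\varphi$ and $I(\varphi)<\infty$ which are limits in measure of sense-preserving homeomorphisms with finite distortion satisfying conditions 1 and 2 of Theorem \ref{thm:main}.

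\begin{theorem}
If $\mathcal A(M;\overline\varphi)$ is nonempty, then $I$ attains its minimum on it. Every minimizer is injective a.e.\ and has positive Jacobian a.e.
\end{theorem}

\begin{proof}
By (b), a minimizing sequence has a subsequence converging weakly in $W^1_p$, and hence in measure, to some $\varphi_0$ with trace $\overline\varphi$. Put
\[
G_i(x,\xi)=\chi_{\{G(x,0)\leq i\}}\inf_{\xi'}\bigl(G(x,\xi')+i|\xi-\xi'|\bigr).
\]
These functions increase to $G$ and define quasiconvex integrands with $0\leq W_i\leq C_i(1+|F|^p)$. Integrals of such integrands are sequentially weakly lower semicontinuous in $W^1_p$ \cite{AF}, and hence so is $I$. Since convergence in measure is metrizable, $\varphi_0\in\mathcal A(M;\overline\varphi)$. No member of this class is constant, so Theorem \ref{thm:main} applies to all of them.
\end{proof}

\section{Examples}\label{sec:examples}

First, $L_1$ cannot be replaced by $L_s$ with $s<1$ in Theorem \ref{thm:main}. Consider the homeomorphisms of $B(0,2)$ given by
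\[
\varphi_k(x)=x\exp\Bigl(-\int_{|x|}^2u_k(r)\,dr\Bigr),\qquad u_k(r)=\min\{k,|r-1|^{-1}\}.
\]
They are uniformly Lipschitz, and $K_I(x,\varphi_k)=1+|x|u_k(|x|)$ is bounded in $L_s$ for every $s<1$. Their limit $x\max\{|x|-1,0\}$ is nonconstant and collapses a ball.

\begin{theorem}\label{thm:example}
Let $n\geq4$ and $\Omega=(-4,4)^n$. There is a mapping $\varphi_0\colon\Omega\to\Omega$ with $J(x,\varphi_0)>0$ a.e.\ which is not injective a.e.\ and has the following properties.
\begin{enumerate}
\item[\rm(a)] There are sense-preserving homeomorphisms $\varphi_k$ of $\Omega$ onto itself, with $J(x,\varphi_k)>0$ a.e., such that $\varphi_k\to\varphi_0$ weakly in $W^1_p$ for all $1\leq p<m$, and $K_I(\cdot,\varphi_k)$ is bounded in $L_s$ for all $s<m/(m-1)$.
\item[\rm(b)] If $n\geq5$, then $\varphi_0$ is a weak $W^1_m$-limit of sense-preserving bi-Lipschitz homeomorphisms of $\Omega$ onto itself.
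\end{enumerate}
\end{theorem}

We open a cavity and extend two fingers into it from opposite sides. Their cross-sections are squeezed onto fine skeleta which can slide past each other. Retraction onto a skeleton is a standard device for Sobolev mappings (see, e.g., \cite{Bet}). The thin spikes in Lemma \ref{lem:pair} are related to the tentacles of \cite{BHM}.

\subsection{Squeezing onto a skeleton}

Let $N=n-1$, $w=(\frac12,\dots,\frac12)\in\R^N$ and $j\in\{m-1,m\}$. Let $Y$ be the $j$-skeleton of the unit lattice in $\R^N$, that is, the set of points with at least $N-j$ integer coordinates. Every $N$-simplex of the barycentric subdivision of the lattice is the join of its $j$-face lying in $Y$ and the opposite face. Write its points as $x=tu+(1-t)v$, with $u\in Y$, $v$ in the opposite face, and $t=t(x)\in[0,1]$. Then
\begin{equation}\label{eq:join}
dx=C\,t^j(1-t)^{N-j-1}\,dt\,du\,dv .
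\end{equation}
In particular, $t^{-p}$ is locally integrable for $p<j+1$.

For $0<\tau\leq\sigma\leq\frac12$, let $\beta$ be affine on $[0,\tau]$ and on $[\tau,1]$, with $\beta(0)=0$, $\beta(\tau)=1-\sigma$, $\beta(1)=1$. Put
\[
\rho_{\tau,\sigma}(x)=\beta(t)u+(1-\beta(t))v .
\]
This is a bi-Lipschitz homeomorphism of $\R^N$ which preserves every simplex. It stretches the uniformly transversal $u$-, $v$- and $t$-directions by $\beta/t$, $(1-\beta)/(1-t)$ and $\beta'$. Hence
\begin{equation}\label{eq:rho}
|D\rho_{\tau,\sigma}|\leq C/t,\qquad|(D\rho_{\tau,\sigma})^{-1}|\leq C/\sigma .
\end{equation}

Call a pair $(\rho,a)$ \emph{admissible} if
\begin{itemize}
\item $\rho$ is a sense-preserving bi-Lipschitz homeomorphism of $\R^N$ which commutes with integer translations and preserves every unit lattice cube;
\item $a\colon\R^N\to[0,1]$ is Lipschitz and $\Z^N$-periodic, and $a(y)\,a(y-w)=0$ for all $y$.
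\end{itemize}

\begin{lemma}\label{lem:pair}
Let $n\geq5$. For every $\varepsilon>0$ there is an admissible pair with
\[
\int_{[0,1]^N}|D\rho|^m\leq C(n),\qquad\int_{[0,1]^N}\bigl(|1-a\circ\rho|^m+|\nabla(a\circ\rho)|^m\bigr)\leq\varepsilon .
\]
\end{lemma}

\begin{proof}
Take $j=m$ and $\delta=1/(2q)$, where $q$ is large and odd. We first cover $Y\cap(Y+w)$ by two families of balls.

If $N=2m$, this set consists of the centers of the $m$-faces, and we denote it by $\mathcal C$. If $N=2m-1$, it is the union of the segments of length $\frac12$ which join the center of an $m$-face to the center of one of its facets. Translation by $w$ permutes these segments and exchanges the two kinds of endpoints. In this case let $\mathcal C$ consist of the points of the segments at distances $0,2\delta,\dots,(q-1)\delta$ from the center of the $m$-face. Then $\mathcal C+w$ consists of the points at distances $\delta,3\delta,\dots,q\delta$.

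In both cases the open balls of radius $0.6\delta$ centered in $\mathcal C\cup(\mathcal C+w)$ cover $Y\cap(Y+w)$. Points of $\mathcal C$ are at least $\sqrt2\,\delta$ apart, so the closed balls of radius $r_1=0.7\delta$ about them are disjoint. Each of these balls meets only those lattice hyperplanes that pass through its center, and meets $Y$ in a flat $m$-disc. The number $\nu$ of balls per unit cube is at most $C$ for odd $n$, and at most $C/\delta$ for even $n$. Since $n\geq5$,
\begin{equation}\label{eq:count}
\nu\delta^{m-1}\to0\quad\text{as }\delta\to0 .
\end{equation}

Put $r_0=r_1e^{-1/\delta}$. We define a homeomorphism $\Psi$ and functions $z,\gamma$. Outside the balls of radius $r_1$ about $\mathcal C$ let $\Psi=\id$, $z=1$, $\gamma=0$. Inside such a ball, let $r$ be the distance from the center, and put
\[
z=\max\{0,\,1+\delta\log(r/r_1)\},\qquad\gamma=\delta/\max\{r,r_0\}.
\]
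There $\Psi$ is the radial mapping whose profile is linear on $[0,r_0]$, is affine in $\log r$ on $[r_0,r_1]$, and takes the values $0.6\delta$ at $r_0$ and $r_1$ at $r_1$. Then $\Psi$ is bi-Lipschitz and preserves $Y$ and every lattice cube. The function $\gamma$ is bounded and upper semicontinuous, and
\[
|D\Psi|\leq C(1+\gamma),\qquad|1-z|+|\nabla z|\leq C\gamma,\qquad\int_{Y\cap[0,1]^N}\gamma^m\,d\mathcal H^m\leq C\nu\delta^{m-1}.
\]

Let $a=b\cdot(z\circ\Psi^{-1})$, where $b$ is a smooth periodic cut-off function equal to $1$ near $Y$. The factor $z\circ\Psi^{-1}$ vanishes on the balls of radius $0.6\delta$ about $\mathcal C$. So $a(y)a(y-w)=0$ if $b$ is supported close enough to $Y$. Moreover, $a\circ\Psi=z$ near $Y$.

Put $\rho=\Psi\circ\rho_{\tau,\tau}$. As $\tau\to0$, we have $\rho_{\tau,\tau}(x)\to u(x)\in Y$ a.e. By \eqref{eq:rho}, both integrands in the lemma are dominated by the integrable function $C_\delta t^{-m}$. Their upper limits are at most $C(1+\gamma(u))^mt^{-m}$ and $C\gamma(u)^mt^{-m}$. By Fatou's lemma and \eqref{eq:join}, the upper limits of the integrals are at most $C(1+\nu\delta^{m-1})$ and $C\nu\delta^{m-1}$. In view of \eqref{eq:count}, it remains to choose $\delta$ and then $\tau$ small.
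\end{proof}

\subsection{Lowering the distortion}

Write $H(F)=|F|\,|F^{-1}|$. We use a theorem of Faraco, Mora-Corral and Oliva \cite{FMO}: \emph{for $2\leq m\leq n$ there is a convex function on $B$ whose gradient $v$ is continuous on $\overline B$, equals the identity on $\partial B$, belongs to $W^1_p(B)$ for all $p<m$, and satisfies $\operatorname{rank}Dv\leq m-1$ a.e.}

\begin{lemma}\label{lem:relax}
Let $f$ be a sense-preserving bi-Lipschitz homeomorphism of $\Omega$ onto itself which is $C^1$ on an open set of full measure. Then $f$ is a uniform limit of sense-preserving homeomorphisms $\varphi$ of $\Omega$ onto itself such that $J(x,\varphi)>0$ a.e.\ and, for all $1\leq p<m$, we have $\varphi\in W^1_p(\Omega)$ and
\[
\int_\Omega|D\varphi|^p\leq C\int_\Omega|Df|^p,\qquad\int_\Omega K_I(x,\varphi)^{p/(m-1)}\leq C\int_\Omega H(Df)^p,
\]
where $C=C(n,p)$.
\end{lemma}

\begin{proof}
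Write a matrix $A$ with $\det A>0$ and least singular value $\ell$ as $A=\frac\ell2O(\id+P^2)$. Here $O$ is a rotation, $P$ is symmetric, $P\geq\id$ and $|P|^2\leq2H(A)$. On the ellipsoid $E_A=P^{-1}\overline B$ put
\[
v_A(x)=\tfrac\ell2\,O\bigl(x+Pv(Px)\bigr).
\]
The mapping in parentheses is continuous and strictly monotone, and $v_A=A$ on $\partial E_A$. Hence $v_A$ is a homeomorphism of $E_A$ onto $AE_A$. The symmetric matrix $\id+P\,Dv\,P$ has all eigenvalues at least $1$, and at most $m-1$ of them differ from $1$. Therefore $J(x,v_A)>0$ a.e., and
\[
|Dv_A|\leq C|A|\bigl(1+|Dv(Px)|\bigr),\qquad K_I(x,v_A)^{1/(m-1)}\leq CH(A)\bigl(1+|Dv(Px)|\bigr).
\]

By Vitali's theorem, almost all of $\Omega$ is covered by disjoint small ellipsoids $x_i+r_iE_{A_i}$, with $A_i=Df(x_i)$, on which $f$ is $C^1$ and $|Df\,A_i^{-1}-\id|\leq\frac12$. Let
\[
h(x)=x_i+r_iA_i^{-1}v_{A_i}\bigl((x-x_i)/r_i\bigr)
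\]
on the $i$th ellipsoid, and let $h=\id$ elsewhere. Then $h$ is a sense-preserving homeomorphism, and we put $\varphi=f\circ h$. On the $i$th ellipsoid $D\varphi=(Df(h)A_i^{-1})\,Dv_{A_i}$. Since $K_I$ is submultiplicative, both estimates hold on each ellipsoid. Summation gives them on $\Omega$. It also shows that the mappings modified on finitely many ellipsoids converge to $\varphi$ in $W^1_p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}

\emph{Step 1: the fingers.} Write $x=(x',x_n)$ and $G=[-1,1]^n$. Fix $\chi\in C_0^\infty((-1,1)^N)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-\frac12,\frac12]^N$. Let $\theta_-$ be the continuous function which vanishes outside $[-2,1]$, is affine on $[-2,-1]$ and on $[-1,1]$, and has $\theta_-(-1)=\frac32$. Put $\theta_+(s)=-\theta_-(-s)$, $\theta=\theta_-+\theta_+$ and
\[
V_0(y)=\bigl(y',\,y_n+\chi(y')\theta(y_n)\bigr).
\]
On $\Omega\setminus G$ the mapping $V_0$ is locally bi-Lipschitz with uniform constants and has positive Jacobian. Each of the two fingers $[-\frac12,\frac12]^N\times[-2,-1)$ and $[-\frac12,\frac12]^N\times(1,2]$ has an image that contains $(-\frac12,\frac12)^n$.

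Fix $\vartheta\in C_0^\infty(\Omega)$ with $\vartheta=0$ for $y_n\leq0$ and $\vartheta=1$ on $[-2,2]^N\times[1,2]$. For an admissible pair $(\rho,a)$ and a large integer $k$, define
\begin{align*}
R(x)&=\bigl(k^{-1}\rho(kx'),\,x_n\bigr),\qquad S(y)=y+k^{-1}\vartheta(y)\,(w,0),\\
V(y)&=\bigl(y',\,y_n+\chi(y')\,[\,a(ky')\theta_-(y_n)+a(ky'-w)\theta_+(y_n)\,]\bigr).
\end{align*}
At most one term in the square brackets is nonzero, and $\theta_\pm'\geq-\frac34$. So the last component of $V$ has derivative at least $\frac14$ in $y_n$. Thus $R$, $S$, $V$ and $F_k=V\circ S\circ R$ are sense-preserving bi-Lipschitz homeomorphisms of $\Omega$ onto itself.

Let $x\in\Omega\setminus G$ and $y=S(R(x))$. Then $|y-x|\leq C/k$, and we claim that
\begin{equation}\label{eq:F}
F_k(x)=\bigl(y',\,x_n+\chi(y')\,a(\rho(kx'))\,\theta(x_n)\bigr).
\end{equation}
Indeed, if $x_n\leq-1$, then $\theta_+=0$ and $ky'=\rho(kx')$. If $x_n\geq1$, then $\theta_-=0$, and $ky'-w=\rho(kx')$ wherever $\chi\theta_+\neq0$. If $|x_n|<1$, then $\chi(y')=0$. It follows that on $\Omega\setminus G$
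\begin{equation}\label{eq:DF}
\begin{aligned}
|DF_k(x)|&\leq C\bigl(1+|D\rho|+k|\nabla(a\circ\rho)|\bigr)(kx'),\\
|F_k(x)-V_0(x)|&\leq C\bigl(k^{-1}+|1-a(\rho(kx'))|\bigr).
\end{aligned}
\end{equation}

\emph{Step 2: the choice of the pair.} For (b), take the pair of Lemma \ref{lem:pair} with $\varepsilon=k^{-m}$. By \eqref{eq:DF} and periodicity, $F_k\to V_0$ in $L_1(\Omega\setminus G)$, and $DF_k$ is bounded in $L_m(\Omega\setminus G)$.

For (a), take $j=m-1$. Then $2j<N$, so $Y\cap(Y+w)=\emptyset$. Fix a smooth periodic $a$ with values in $[0,1]$, equal to $1$ near $Y$, such that $a(y)a(y-w)=0$. Fix $\sigma$ so that $a=1$ on $\{t\geq1-\sigma\}$, and let $\rho=\rho_{\tau,\sigma}$. Then $a\circ\rho=1$ on $\{t\geq\tau\}$.

Write $t=t(kx')$. On the part of $\Omega\setminus G$ where $t>\tau$, formula \eqref{eq:F} reads $F_k=V_0\circ S\circ R$. So \eqref{eq:rho} gives $|DF_k|+H(DF_k)\leq C/t$ there. On the remaining part the same bound holds with a constant $C_k\geq1$ independent of $\tau$. Choose $\tau\leq1/k$ so small that
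\[
\int_{[0,1]^N\cap\{t\leq\tau\}}(C_k/t)^{m-1/k}\leq1 .
\]
Then $F_k\to V_0$ in $L_1(\Omega\setminus G)$, and both $|DF_k|$ and $H(DF_k)$ are bounded in $L_p(\Omega\setminus G)$ for every $p<m$.

\emph{Step 3: the cavity.} Let $\|x\|=\max_i|x_i|$. For $0<r\leq1$, let $c_r$ be the radial mapping, with respect to this norm, whose profile is affine on $[0,r]$ and on $[r,4]$ and takes $0,r,4$ to $0,1,4$. As $r\to0$, the mappings $c_r$ converge off the origin to a locally bi-Lipschitz mapping $c_0$ of $\Omega\setminus\{0\}$ onto $\Omega\setminus G$. Put
\[
\varphi_0=V_0\circ c_0 .
\]
This mapping has positive Jacobian a.e. By Step 1, it takes two disjoint open sets onto the same cube in a locally bi-Lipschitz way. So it is not injective a.e.

On $\Omega\setminus rG$ we have $|Dc_r|\leq C/\|x\|$, $|(Dc_r)^{-1}|\leq C$ and $J(x,c_r)\geq\|x\|^{1-n}/C$. Hence $|Dc_r|^p+H(Dc_r)^p\leq CJ(x,c_r)$ for $p\leq n-1$. For such $p$, a change of variables gives
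\[
\int_\Omega|D(F_k\circ c_r)|^p\leq C\int_{\Omega\setminus G}|DF_k|^p+C(F_k)\,r .
\]
The same inequality holds with $H(D\,\cdot)$ in place of $|D\,\cdot|$. Choose $r_k\to0$ so that the last terms are at most $1$, and put $f_k=F_k\circ c_{r_k}$. Since $J(x,c_r)$ is bounded below, $f_k\to\varphi_0$ in $L_1(\Omega)$.

In case (b), $f_k$ is bounded in $W^1_m$, and the proof is complete. In case (a), $f_k$ is $C^1$ on an open set of full measure, and $|Df_k|$, $H(Df_k)$ are bounded in $L_p$ for every $p<m$. Lemma \ref{lem:relax} provides the required $\varphi_k$, with $|\varphi_k-f_k|<1/k$. \qed

\appendix
\section{Appendix, Spheres in the complement of a torus}

The invariant used in Lemma \ref{lem:four} is obtained from the classical equivariant intersection number (see \cite{Wall}) and the exact sequence of an infinite cyclic covering \cite{Mil}.

Let $T\subset\R^4$ be a smooth oriented torus and $X=\R^4\setminus T$. The linking number with $T$ defines an infinite cyclic covering $\pi\colon\widehat X\to X$, with generating deck transformation $\tau$. For $\xi,\eta\in H_2(\widehat X)$ define the finite sum
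\[
\mathcal I(\xi,\eta)=\sum_{j\in\Z}j\,(\xi\cdot\tau^j\eta),
\]
where the dot is the intersection number.

\begin{lemma}\label{lem:app}
The number $\mathcal I(\xi,\eta)$ depends only on $\pi_*\xi$ and $\pi_*\eta$.
\end{lemma}

\begin{proof}
Closed surfaces in $\R^4$ have intersection number zero, so
\[
\sum_j\xi\cdot\tau^j\eta=\pi_*\xi\cdot\pi_*\eta=0 .
\]
Shifting the index gives $\mathcal I(\tau\xi,\eta)=\mathcal I(\xi,\eta)=\mathcal I(\xi,\tau\eta)$. The short exact sequence of chain complexes
\[
0\to C_*(\widehat X)\xrightarrow{\tau-1}C_*(\widehat X)\xrightarrow{\pi}C_*(X)\to0
\]
shows that the kernel of $\pi_*$ is $(\tau-1)H_2(\widehat X)$, and the lemma follows.
\end{proof}

Mappings $g\colon S_1\to X$ and $h\colon S_2\to X$ of oriented $2$-spheres lift to $\widehat X$. Thus $\mathcal I(g,h)$ is defined and depends only on their classes in $H_2(X)$. It vanishes when their images are disjoint.

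Now let $S_i$, $P$, $Q$, $\gamma_i$ be as in Section 2. Suppose that all zeros of $g(x)-h(x')$ lie in two products of discs, about $(P,P)$ and about $(Q,Q)$. Suppose also that the two discs about $P$ are mapped into one ball in $X$, and likewise for $Q$. The two groups of zeros have opposite total indices $-d$ and $d$. Close up $g(\gamma_1)$ and $h(\gamma_2)$ inside the two balls, and let $L$ be the linking number of the resulting loop with $T$. Each group contributes to a single intersection number $\xi\cdot\tau^j\eta$, and the two values of $j$ differ by $L$. With a fixed orientation convention for the loop, this gives
\begin{equation}\label{eq:index}
\mathcal I(g,h)=d\cdot L .
\end{equation}

\end{document}
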